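\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{An Asymptotic Form of the Bilu--Linial Conjecture\\ via Decoupled Determinant Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

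\begin{document}
\maketitle

\begin{abstract}
The Bilu--Linial conjecture asked for an edge signing $\sigma$ of any $d$-regular graph with spectral radius $\rho(A_\sigma)\le2\sqrt{d-1}$. It is now known to fail for every $d\ge3$, and the best general upper bound has been $\sqrt{5(d-1)}$. We prove that the conjecture is asymptotically true: every finite graph of maximum degree at most $d$ has a signing with
\[
 \rho(A_\sigma)^2\le 4(d-1)+O(d^{-1/64}).
\]
We also obtain the explicit bounds $2\sqrt d+500/\sqrt d$ and $\sqrt{14d/3-4}$ on $\rho(A_\sigma)$. The second improves on $\sqrt{5(d-1)}$ for every $d\ge4$.

The proof weights a random signing by powers of two determinants, one for each end of the spectrum, taken over two different vertex sets. A Gaussian comparison bounds the interference between the two ends. For large powers, a variance term cancels the leading part of this interference.

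Finally, we construct $d$-regular graphs on which every signing has $\rho(A_\sigma)^2\ge4(d-1)+\Omega(d^{-3})$. Thus the error term cannot decay faster than a power of $d$.
\end{abstract}

\section{Introduction}

The adjacency operator of the infinite $d$-regular tree has norm $2\sqrt{d-1}$. By the Alon--Boppana theorem~\cite{Nil91}, no smaller number bounds the nontrivial eigenvalues of an infinite family of finite $d$-regular graphs. Connected graphs whose nontrivial eigenvalues obey this bound in absolute value are called Ramanujan~\cite{LPS88}.

Bilu and Linial~\cite{BL06} suggested building such graphs by repeated doubling. The $2$-lifts of $G=(V,E)$ are described by signings $\sigma:E\to\{-1,+1\}$, and passing to the lift adds the eigenvalues of the signed adjacency matrix $A_\sigma$ to those of $G$. This led them to the following conjecture on the spectral radius $\rho(A_\sigma)$.

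\begin{conjecture}[Bilu--Linial]\label{conj}
If $G$ is finite and $d$-regular, $d\ge2$, then $\min_\sigma\rho(A_\sigma)\le2\sqrt{d-1}$.
\end{conjecture}

Marcus, Spielman, and Srivastava~\cite{MSS15} proved this for bipartite graphs. In general it is false: Xu~\cite{Xu26} found a cubic counterexample, and Beiruty~\cite{Bei26a} found one for every $d\ge3$. The problem is therefore to estimate
\[
 \rho_d:=\sup_G\ \min_\sigma\ \rho(A_\sigma),
\]
where $G$ ranges over finite graphs of maximum degree at most $d$.

Ravichandran and Srivastava~\cite{RS21} showed that $\rho_d\le2\sqrt2\sqrt{d-1}$. Lin and Zhou~\cite{LZ26} lowered the coefficient to $(3+\sqrt5)/2$. Beiruty lowered it to $1+\sqrt2$ in~\cite{Bei26a}, and then proved in~\cite{Bei26b} that
\begin{equation}\label{eq:record}
 \rho_d\le\sqrt{5(d-1)}.
\end{equation}
To our knowledge, \eqref{eq:record} is the best previous bound for large $d$. It leaves a gap of order $\sqrt d$ above the Ramanujan threshold. We show that the true gap is $o(d^{-1/2})$.

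\subsection{Our contributions}

\subsection*{The asymptotically optimal bound}

\begin{theorem}[Asymptotic Bilu--Linial bound]\label{thm:main}
There is an absolute constant $K_0$ such that every finite graph of maximum degree at most $d$, $d\ge2$, has a signing $\sigma$ with
\[
 \rho(A_\sigma)^2\le4(d-1)+K_0\,d^{-1/64}.
\]
In particular, $\rho_d\le2\sqrt{d-1}+O(d^{-33/64})$, and $\rho_d<2\sqrt d$ for all large $d$.
\end{theorem}

Nothing is assumed about the number of vertices or the short cycles of the graph. We have not optimized the exponent $1/64$.

\begin{remark}
By iteration, every $d$-regular graph is the base of an infinite tower of $2$-lifts in which all new eigenvalues have absolute value at most $2\sqrt{d-1}+O(d^{-33/64})$.
\end{remark}

\subsection*{Explicit bounds in every degree}

\begin{theorem}[Explicit signing bounds]\label{thm:explicit}
Every finite graph of maximum degree at most $d$, $d\ge2$, satisfies
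\begin{align}
 \min_\sigma\rho(A_\sigma)&<2\sqrt d+\frac{500}{\sqrt d},\label{eq:first}\\
 \min_\sigma\rho(A_\sigma)^2&<\frac{14}{3}\,d-4.\label{eq:uniform}
\end{align}
\end{theorem}

The bound \eqref{eq:uniform} is smaller than $5(d-1)$ for every $d\ge4$. Together with $\rho(A_\sigma)\le d$ for $d\le3$, it reduces the universal coefficient of $\sqrt{d-1}$ from $\sqrt5\approx2.2361$ to $2\sqrt{11}/3\approx2.2111$.

\subsection*{Necessity of a polynomial error term}

\begin{theorem}[Lower bound]\label{thm:lower}
For every $d\ge4$ there is a finite $d$-regular graph on which every signing satisfies
\[
 \rho(A_\sigma)\ge2\sqrt{d-1}+\frac1{250}(d-1)^{-7/2}.
\]
\end{theorem}

This improves the exponent $15/2$ stated in a remark of~\cite{Bei26a}. Theorems~\ref{thm:main} and~\ref{thm:lower} together give $\rho_d^2=4(d-1)+d^{-\Theta(1)}$.

\subsection{Technical overview}

Fix a target radius $r$ and put $W=A_\sigma/r$. For vertex sets $S$ and $T$, we give a signing the weight
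\[
 \det(I-W[S])^p\,\det(I+W[T])^p
\]
if both matrices are positive definite, and weight zero otherwise. We want the total weight to be positive when $S=T=V$. Adding a vertex $v$ to $S$ multiplies the first determinant by a Schur complement $X=1-s^\top Cs$, where $s$ lists the signs at $v$ and $C\succeq0$. Adding $v$ to $T$ gives a similar factor $Y=1-s^\top Bs$.

If one insists on $S=T$, the two factors arrive together, and one must allow for one of them being small while the other is large. We add $v$ to one set at a time. Then only $X$ has to be estimated, but the law of $s$ is tilted by $Y_+^p$. For a Gaussian vector $s$, such a tilt can only decrease the mean of $s^\top Cs$, because $B$ and $C$ are both positive semidefinite. For signs the same holds up to an error $O(1/d)$. With $p=4$ this already proves \eqref{eq:first}.

Theorem~\ref{thm:main} requires an error $o(1/d)$. We let $p$ be a small power of $d$ and estimate the resolvents of $W$ under the weighted measure. The harmful part of the tilt is then bounded by $4pr^{-4}\theta$, where $\theta=O(d)$ is a weighted count of the triangles at $v$. The power $X_+^p$ favors large values of $X$, and this yields a gain of at least $(4p-8)r^{-4}(\theta+\theta^2/(8d))$, up to smaller errors. The leading terms cancel, and the net loss is $O(1/(pd))$.

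\subsection{Relation to prior work and recent progress}

Determinant weights combined with vertex insertion and deletion were introduced for this problem by Jadbabaie, Saberi, and Sra~\cite{JSS26}. Beiruty~\cite{Bei26a,Bei26b} developed them into the extremal argument behind \eqref{eq:record}. Those works use a single vertex set, and \cite{JSS26,Bei26b} also give efficient algorithms. The underlying scalar recursion goes back to Heilmann and Lieb~\cite{HL72}. What we add is the use of two vertex sets and large powers, the comparison in Lemma~\ref{lem:comparison}, and the cancellation described above.

The theorem of Lin and Zhou~\cite{LZ26} applies to all signings whose mixed determinantal polynomial has small roots. They show that this condition alone cannot give a coefficient below $2.545$, and we do not use it. The coefficient $2+o(1)$ was known for random signings under extra hypotheses: when $d\gg\log|V|$~\cite{BvH16}, or when all balls of a suitably large radius contain at most one cycle~\cite{MOP20}.

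Several of our tools are standard. We use Lindeberg's replacement method, with a positivity observation in the spirit of Eaton~\cite{Eat70}. For log-concave tilts, the sign of the Gaussian correlation is a case of Harg\'e's inequality~\cite{Har04}. Section~\ref{sec:resolvent} follows the Schur complement approach to local laws for random matrices; see, e.g.,~\cite{AEK17}. The proof of \eqref{eq:uniform} refines that of~\cite{Bei26b}. The proof of Theorem~\ref{thm:lower} repeats the triangle layer and the paired test vectors of~\cite{Bei26a} periodically.

\subsection{Organization}

Section~\ref{sec:prelim} sets up the weights. Section~\ref{sec:comparison} proves the Gaussian comparison and deduces \eqref{eq:first} for $d\ge2000$. Section~\ref{sec:resolvent} contains the resolvent estimates, and Section~\ref{sec:bounds} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:explicit}. The lower bound is in Section~\ref{sec:lower}, and open questions are in Section~\ref{sec:conclusion}.

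\section{Notation and probabilistic background}\label{sec:prelim}

\subsection{Notation}

Throughout, $G=(V,E)$ is a finite simple graph of maximum degree at most $d$, with adjacency matrix $A_G$ and neighborhoods $N(u)$. We write $S-v=S\setminus\{v\}$, also when $v\notin S$, and $x_+=\max(x,0)$. For a matrix $M$, the symbols $M[S]$, $\norm M$, and $\norm M_F$ denote a principal submatrix, the operator norm, and the Frobenius norm. For a random variable, $\norm\cdot_k$ is the $L^k$ norm.

\subsection{Determinant weights}\label{sec:weights}

Fix $r>0$ and an integer $p\ge4$, and put $t=r^{-2}$ and $W=A_\sigma/r$. For $S\subseteq V$, let $D_S^\pm=\det(I\mp W[S])$ if this matrix is positive definite, and $D_S^\pm=0$ otherwise. By convention $D^\pm_\emptyset=1$. When $D_S^\pm>0$, let
\[
 R_S^\pm=(I\mp W[S])^{-1},
\]
extended by zeros to a $V\times V$ matrix. For a uniformly random signing of $G$, define
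\[
 Z(S,T)=\E_\sigma\,(D_S^+D_T^-)^p .
\]
Thus $Z(V,V)>0$ if and only if some signing has $\rho(A_\sigma)<r$.

When $Z(S,T)>0$, let $\mu_{S,T}$ be the probability measure on signings proportional to $(D_S^+D_T^-)^p$, with expectation $\E_{S,T}$. The map $\sigma\mapsto-\sigma$ shows that $Z(S,T)=Z(T,S)$. It also turns every statement about $R^+$ into one about $R^-$, and we use this symmetry freely. The cofactor formula $D_S^+(R_S^+)_{uu}=D_{S-u}^+$, valid when $D_S^+>0$, gives
\begin{equation}\label{eq:deletion}
 \E_{S,T}\bigl[(R_S^+)_{uu}^{\,p}\bigr]\le\frac{Z(S-u,T)}{Z(S,T)}\qquad(u\in S).
\end{equation}

Now fix $v\in S$ and suppose $Z(S-v,T)>0$. Put $N=N(v)$ and $s=(\sigma(vu))_{u\in N}$, and define
\begin{equation}\label{eq:BC}
 \begin{gathered}
 C=tR_{S-v}^+[N],\qquad
 B=\begin{cases}tR_{T-v}^-[N],&v\in T,\\0,&v\notin T,\end{cases}\\
 X=1-s^\top Cs,\qquad Y=1-s^\top Bs,\qquad q=s^\top Cs-\tr C.
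 \end{gathered}
\end{equation}
Under $\mu_{S-v,T-v}$, the vector $s$ is uniform and independent of all other signs, hence of the positive semidefinite matrices $B$ and $C$. Schur complements give
\[
 D_S^+=D_{S-v}^+X_+,\qquad D_T^-=D_{T-v}^-Y_+,\qquad (R_S^+)_{vv}=1/X\quad\text{if }X>0.
\]
So $\mu_{S-v,T}$ is proportional to $Y_+^p\,\mu_{S-v,T-v}$, and $\mu_{S,T}$ is proportional to $X_+^p\,\mu_{S-v,T}$. By Jensen's inequality,
\begin{equation}\label{eq:insertion}
 \frac{Z(S,T)}{Z(S-v,T)}=\E_{S-v,T}X_+^p\ge(\E_{S-v,T}X)_+^p,
\end{equation}
where
\begin{equation}\label{eq:meanX}
 \E_{S-v,T}X=1-\E_{S-v,T}\tr C-\frac{\E_{S-v,T-v}[Y_+^pq]}{\E_{S-v,T-v}Y_+^p}.
\end{equation}

\subsection{Functions of random signs}

For a uniform sign vector $s$ and symmetric matrices $B,C$,
\begin{equation}\label{eq:cov}
 \Cov(s^\top Bs,s^\top Cs)=2\tr(BC)-2\sum_uB_{uu}C_{uu}.
\end{equation}
Bonami's inequality~\cite[Theorem~9.21]{OD14} states that every polynomial $F(s)$ of degree at most two satisfies
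\begin{equation}\label{eq:bonami}
 \norm F_k\le(k-1)\norm F_2\qquad(k\ge2).
\end{equation}
In particular, $\norm{s^\top Ms-\tr M}_k\le\sqrt2\,k\norm M_F$ for every square matrix $M$.

Call $F:\R\to\R$ \emph{tame} if it is $C^3$, its third derivative is locally Lipschitz, and $F^{(4)}$, defined almost everywhere, has at most polynomial growth.

\begin{lemma}[Replacing one sign]\label{lem:peano}
Let $s$ be a uniform sign and $\gamma$ a standard Gaussian. There is a symmetric random variable $\zeta$ with a density, with $\E\zeta^2\le1$ and $\E\zeta^4\le1$, such that every tame $F$ satisfies
\[
 \E F(s)=\E F(\gamma)-\tfrac1{12}\E F^{(4)}(\zeta).
\]
\end{lemma}

\begin{proof}
The first three moments of $s$ and $\gamma$ agree. Taylor's formula with integral remainder therefore gives $\E F(\gamma)-\E F(s)=\int F^{(4)}(y)k(y)\,dy$, where
\[
 12k(y)=\E(|\gamma|-|y|)_+^3-(1-|y|)_+^3.
\]
The function $w\mapsto(\sqrt w-|y|)_+^3$ is convex on $[0,\infty)$, so $k\ge0$ by Jensen's inequality. Taking $F=y^4,y^6,y^8$ shows that $12k$ is a probability density with second moment $7/15$ and fourth moment $26/35$.
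\end{proof}

\section{A one-sided Gaussian comparison}\label{sec:comparison}

The next lemma bounds the last term of \eqref{eq:meanX}. Its Gaussian main term has the favorable sign for all positive semidefinite $B$ and $C$.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $B,C\succeq0$ be fixed matrices, and let $\phi$ be tame, nondecreasing, and zero on $(-\infty,0]$. Put $\Phi(\xi)=\phi(1-\xi^\top B\xi)$. Suppose that, almost everywhere on each line parallel to the $u$th axis,
\[
 -\partial_u^2\Phi\le L_2B_{uu},\qquad|\partial_u^3\Phi|\le L_3B_{uu}^{3/2},\qquad|\partial_u^4\Phi|\le L_4B_{uu}^2.
\]
Let $\nu\ge0$ be the least eigenvalue of $M=\E[\phi'(1-\gamma^\top B\gamma)\gamma\gamma^\top]$, where $\gamma$ is a standard Gaussian vector. Then a uniform sign vector $s$ satisfies
\begin{align*}
 \E[\Phi(s)(s^\top Cs-\tr C)]\le{}&-2\nu\tr(BC)+L_2\sum_uB_{uu}C_{uu}\\
 &+\norm C_F\Bigl(\frac{2L_3}3\Bigl(\sum_uB_{uu}^3\Bigr)^{1/2}+\frac{\sqrt2L_4}{12}\sum_uB_{uu}^2\Bigr).
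\end{align*}
\end{lemma}

\begin{proof}
Write $q(\xi)=\xi^\top C\xi-\tr C$. Gaussian integration by parts gives
\[
 \E[\Phi(\gamma)q(\gamma)]=\E[\nabla\Phi(\gamma)^\top C\gamma]=-2\tr(MBC).
\]
In an orthonormal eigenbasis of $B$, the matrix $M$ is diagonal, by symmetry under coordinate reflections. Hence $MB\succeq\nu B$, and the Gaussian expectation is at most $-2\nu\tr(BC)$.

Now replace the coordinates one at a time. By Lemma~\ref{lem:peano},
\[
 \E[\Phi q(s)]-\E[\Phi q(\gamma)]
 =-\frac1{12}\sum_u\E\bigl[q\,\partial_u^4\Phi+8(C\xi)_u\,\partial_u^3\Phi+12C_{uu}\,\partial_u^2\Phi\bigr].
\]
The $u$th term is evaluated at a vector $\xi$ with independent symmetric coordinates. Its $u$th coordinate is $\zeta$, and the others are signs or Gaussians. All coordinates satisfy $\E\xi_w^2\le1$ and $\E(\xi_w^2-1)^2\le2$, and $\E\xi_w^2=1$ for $w\ne u$. Expanding the squares gives $\E q(\xi)^2\le2\norm C_F^2$ and $\E(C\xi)_u^2\le\sum_wC_{uw}^2$. The claim follows from the derivative bounds and Cauchy--Schwarz.
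\end{proof}

\subsection{The optimal leading coefficient}

\begin{proof}[Proof of \eqref{eq:first} for $d\ge2000$]
Take $p=4$, $g=2+500/d\le9/4$, and $r=g\sqrt d$. We prove by induction on $|S|+|T|$ that
\[
 Z(S,T)>0\qquad\text{and}\qquad Z(S-v,T)\le g^4Z(S,T)\quad(v\in S).
\]
Since $Z(\emptyset,\emptyset)=1$ and $Z$ is symmetric, only the second assertion needs proof.

We apply Lemma~\ref{lem:comparison} with $\phi(y)=y_+^4$. On a line parallel to the $u$th axis, $\Phi$ is either constant or of the form $a^4P(\sqrt{B_{uu}/a}\,(\xi_u-y_0))$, where $0<a\le1$ and $P(y)=(1-y^2)_+^4$. On $(-1,1)$,
\[
 P''=-8(1-y^2)^2(1-7y^2),\quad P'''=48y(1-y^2)(3-7y^2),\quad P^{(4)}=48(3-30y^2+35y^4).
\]
Maximizing these expressions shows that we may take $L_2=8$, $L_3=32$, and $L_4=384$.

By \eqref{eq:deletion} and induction, all diagonal entries of $B$ and $C$ have $L^4(\mu_{S-v,T-v})$ norm at most $tg=1/(gd)$. Apply the lemma conditionally on $B$ and $C$, and then use $\norm C_F\le\tr C$ and Cauchy--Schwarz. This gives
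\[
 \E_{S-v,T-v}[Y_+^4q]\le\frac{8g^3+\frac{64}3g^{5/2}+32\sqrt2\,g^2}{g^5d}\le\frac{500}{g^5d},
\]
since the numerator is less than $483$ for $g\le9/4$. Induction also gives
\[
 \E_{S-v,T-v}Y_+^4=\frac{Z(S-v,T)}{Z(S-v,T-v)}\ge g^{-4},\qquad\E_{S-v,T}\tr C\le\frac1g.
\]
By \eqref{eq:meanX}, $\E_{S-v,T}X\ge1-1/g-500/(gd)=1/g$. Now \eqref{eq:insertion} completes the induction, and $Z(V,V)>0$.
\end{proof}

For $d<2000$, the right side of \eqref{eq:first} exceeds $\frac94\sqrt d$. In that range \eqref{eq:first} follows from \eqref{eq:uniform}, which is proved in Section~\ref{sec:alldegrees}.

\section{Resolvent estimates under the weighted measures}\label{sec:resolvent}

In this section and in Section~\ref{sec:large}, $d$ is large and
\begin{equation}\label{eq:parameters}
 p=\lfloor d^{1/64}\rfloor,\quad\delta=p^{-2},\quad\eta=p^{-10},\quad
 \eps=\frac K{pd},\quad g=\frac2{1-\eps},\quad r=g\sqrt{d-1}.
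\end{equation}
The absolute constant $K$ is chosen at the end of the proof, and $d$ is so large that $\eps\le1/d$. All implied constants are absolute and independent of $K$. Note that
\begin{equation}\label{eq:relations}
 d^{-1/2}\le p^{-32},\qquad td=\tfrac14+O(1/d),\qquad1-(d-1)tg-1/g=\eps.
\end{equation}

Let $\tau\in\{\eta,\delta\}$. When $D_S^\pm>0$, define
\[
 Q_S^\pm(\tau)=\bigl((1+\tau^2)I\mp W[S]\bigr)^{-1},
\]
again extended by zeros. Then $0\preceq Q_S^\pm(\tau)\preceq R_S^\pm$ and $\norm{Q_S^\pm(\tau)}\le\tau^{-2}$, and the diagonal entries indexed by $S$ are at least $1/2$. We compare these entries with a solution $m=m^S(\tau)$ of
\begin{equation}\label{eq:dyson}
 m_u=\Bigl(1+\tau^2-t\sum_{w\sim u}m_w\Bigr)^{-1}\quad(u\in S),\qquad m_u=0\quad(u\notin S).
\end{equation}
The right side defines a monotone map of $[0,2-\tau]^V$ into itself, because
\[
 (2-\tau)\bigl(1+\tau^2-td(2-\tau)\bigr)=1+\tfrac74\tau^2-\tau^3+O(1/d)\ge1.
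\]
Let $m^S(\tau)$ be the limit of its iterates starting from zero. Then $1/2\le m_u^S(\tau)\le2-\tau$ for $u\in S$, and $m^S(\tau)$ increases with $S$. We will often use that
\begin{equation}\label{eq:contract}
 x(2-\tau)\le4\quad\text{and}\quad td\,x(2-\tau)\le1-\tau/3\qquad\text{for }0\le x\le2+\eta^2.
\end{equation}

Call a pair $(S,T)$ \emph{admissible} if $Z(S,T)>0$ and every $v\in S$ satisfies the following.
\begin{itemize}
\item[(a)] $\bigl(Z(S-v,T)/Z(S,T)\bigr)^{1/p}\le m_v^S(\tau)+24\tau$ for both $\tau\in\{\eta,\delta\}$.
\item[(b)] If $v$ has at most $d-1$ neighbors in $S$, then $\E_{S,T}(R_S^+)_{vv}\le g$.
\end{itemize}
By \eqref{eq:deletion}, condition (a) implies that, under $\mu_{S,T}$,
\begin{equation}\label{eq:Lp}
 \norm{(R_S^+)_{vv}}_p\le m_v^S(\tau)+24\tau\le3.
\end{equation}

We will prove by induction that all pairs are admissible. For the rest of this section, assume that all pairs of total size at most $n$ are admissible, and fix $(S,T)$ with $|S|+|T|\le n$. Expectations and norms refer to $\mu_{S,T}$ unless indicated otherwise.

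\subsection{Diagonal entries}

Let $u\in S$, and let $a$ be the $u$th column of $W$. Two applications of (a) show that the density of $\mu_{S,T}$ with respect to $\mu_{S-u,T-u}$ is at most $9^p$, since the Schur complements are at most one. Under the latter measure the signs at $u$ are uniform. So if a matrix $M$ does not depend on these signs, \eqref{eq:bonami} gives
\begin{equation}\label{eq:concentration}
 \norm[\Big]{a^\top Ma-t\sum_{w\sim u}M_{ww}}_p
 \le13\,pt\,\Bigl(\E_{S-u,T-u}\norm{M[N(u)]}_F^p\Bigr)^{1/p}.
\end{equation}
For $Q=Q_S^\pm(\tau)$ and $\widetilde Q=Q_{S-u}^\pm(\tau)$, whenever they are defined, block inversion gives
\begin{equation}\label{eq:block}
 \frac1{Q_{uu}}=1+\tau^2-a^\top\widetilde Qa,\qquad
 Qe_u=Q_{uu}(e_u\pm\widetilde Qa),\qquad
 Q-\widetilde Q=\frac{Qe_ue_u^\top Q}{Q_{uu}}.
\end{equation}
In particular, $Q-\widetilde Q$ has rank one and norm at most $\tau^{-2}$.

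\begin{lemma}\label{lem:diagonal}
Write $R=R_S^+$, $Q(\tau)=Q_S^+(\tau)$, and $m(\tau)=m^S(\tau)$. For every vertex $u$,
\begin{align}
 \norm{(m_u(\eta)-Q_{uu}(\eta))_+}_p&=O(\eta),\label{eq:diag1}\\
 \E|R_{uu}-m_u(\eta)|+\E|Q_{uu}(\eta)-m_u(\eta)|&=O(\eta),\label{eq:diag2}\\
 \E|Q_{uu}(\delta)-m_u(\delta)|&=O(\eta/\delta).\label{eq:diag3}
\end{align}
The same estimates hold for $R_T^-$, $Q_T^-$, and $m^T$.
\end{lemma}

\begin{proof}
All terms vanish for $u\notin S$. Fix $\tau$ and let $u\in S$. By \eqref{eq:dyson} and \eqref{eq:block},
\begin{equation}\label{eq:selfconsistent}
 \frac{Q_{uu}-m_u}{Q_{uu}m_u}=\frac1{m_u}-\frac1{Q_{uu}}=t\sum_{w\sim u}(Q_{ww}-m_w)+\Xi_u,
\end{equation}
where $\Xi_u=a^\top\widetilde Qa-t\sum_{w\sim u}Q_{ww}$. We have $\norm{\widetilde Q[N(u)]}_F^2\le\tau^{-2}\tr R_{S-u}^+[N(u)]$. So \eqref{eq:concentration}, the bound \eqref{eq:Lp} for $(S-u,T-u)$, and the rank-one estimate give
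\[
 \norm{\Xi_u}_p=O(p\tau^{-1}d^{-1/2}+t\tau^{-2})=O(\tau\eta).
\]

Take $\tau=\eta$. Considering the event $Q_{uu}\le m_u$ in \eqref{eq:selfconsistent}, we obtain
\[
 (m_u-Q_{uu})_+\le(2-\eta)^2\Bigl(t\sum_{w\sim u}(m_w-Q_{ww})_++|\Xi_u|\Bigr).
\]
By \eqref{eq:contract}, the number $x=\max_u\norm{(m_u-Q_{uu})_+}_p$ satisfies $x\le(1-\eta/3)x+O(\eta^2)$. This proves \eqref{eq:diag1}.

Since $Q_{uu}\le R_{uu}$, both differences in \eqref{eq:diag2} have mean at most $24\eta$ by \eqref{eq:Lp}. Their negative parts have mean $O(\eta)$ by \eqref{eq:diag1}. This proves \eqref{eq:diag2}, and shows that $\E(R_{uu}-2)_+=O(\eta)$.

Now take $\tau=\delta$. We have $Q_{uu}\le2+(R_{uu}-2)_+$ and $|1/m_u-1/Q_{uu}|\le2$. Hence \eqref{eq:selfconsistent} gives
\[
 |Q_{uu}-m_u|\le2(2-\delta)\Bigl(t\sum_{w\sim u}|Q_{ww}-m_w|+|\Xi_u|\Bigr)+4(R_{uu}-2)_+.
\]
So $x=\max_u\E|Q_{uu}-m_u|$ satisfies $x\le(1-\delta/3)x+O(\eta)$, which proves \eqref{eq:diag3}.
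\end{proof}

\subsection{Estimating the triangle term}

Write $R^+=R_S^+$, $R^-=R_T^-$, $m^+=m^S(\delta)$, and $m^-=m^T(\delta)$. Fix $U\subseteq V$ with $|U|\le d$. For $\alpha\in\{+,-\}$, put
\begin{equation}\label{eq:theta}
 \theta_\alpha=t\sum_{u\in U}\ \sum_{w\in U\cap N(u)}m_u^+m_u^\alpha\,m_w^+m_w^\alpha .
\end{equation}
Then $0\le\theta_\alpha=O(d)$. When $U$ is the neighborhood of a vertex, $\theta_\alpha$ is a weighted count of the triangles through that vertex.

\begin{lemma}\label{lem:twopoint}
Let $\cE$ be an event with $\Prob(\cE^c)\le\delta$. For both choices of $\alpha$,
\[
 \E\bigl[\one_\cE\tr(R^+[U]R^\alpha[U])\bigr]
 \ge\E\sum_{u\in U}R_{uu}^+R_{uu}^\alpha+\alpha\theta_\alpha+\frac{\theta_\alpha^2}{8d}-O(d\delta).
\]
\end{lemma}

\begin{proof}
Let $Q^+=Q_S^+(\delta)$ and $Q^-=Q_T^-(\delta)$, and let $\Pi$ be the coordinate projection onto $U$. Put $c_u=m_u^+m_u^\alpha$ and $F_u=(Q^+\Pi Q^\alpha)_{uu}$. Since $R^\pm\succeq Q^\pm\succeq0$,
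\begin{equation}\label{eq:traceF}
 \tr(R^+[U]R^\alpha[U])\ge\tr(Q^+[U]Q^\alpha[U])=\sum_{u\in U}F_u.
\end{equation}

We derive an approximate linear equation for $F$. If $c_u=0$, then $F_u=0$. Otherwise \eqref{eq:block} gives
\begin{equation}\label{eq:F}
 \frac{F_u}{Q_{uu}^+Q_{uu}^\alpha}=\one_U(u)+\alpha\,a^\top\widetilde Q^+\Pi\widetilde Q^\alpha a.
\end{equation}
The matrices $\widetilde Q^+\Pi\widetilde Q^\alpha$ and $Q^+\Pi Q^\alpha$ have norm at most $\delta^{-4}$, and their difference has rank at most two. By \eqref{eq:concentration}, the quadratic form in \eqref{eq:F} equals $t\sum_{w\sim u}F_w$ up to an error of $L^1$ norm $O(p\delta^{-4}d^{-1/2})=O(\delta^2)$.

Next we replace the denominator in \eqref{eq:F} by $c_u$. Since $(Q^\pm)^2\preceq\delta^{-2}Q^\pm$, we have $|F_u|\le\delta^{-2}(Q_{uu}^+Q_{uu}^\alpha)^{1/2}$. For $x,y\ge1/2$ and $x_0,y_0\in[1/2,2]$,
\[
 \sqrt{xy}\,\Bigl|\frac1{xy}-\frac1{x_0y_0}\Bigr|=O(|x-x_0|+|y-y_0|),
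\]
as one sees by treating $\max(x,y)\le4$ and $\max(x,y)>4$ separately. By \eqref{eq:diag3}, the replacement costs $O(\eta\delta^{-3})=O(\delta^2)$ in $L^1$. With $\Delta=\diag(c_u)$, we conclude that
\[
 F=\Delta(\one_U+\alpha tA_GF)+\Xi',\qquad\max_u\E|\Xi'_u|=O(\delta^2).
\]

The row sums of $t\Delta A_G$ are at most $1-\delta/3$. Hence $\E|F_u-\bar F_u|=O(\delta)$ for the deterministic vector $\bar F=(I-\alpha t\Delta A_G)^{-1}\Delta\one_U$. Put $L=t\Delta^{1/2}A_G\Delta^{1/2}$ and $b=\Delta^{1/2}\one_U$. The matrix $L$ is symmetric and has the same eigenvalues as $t\Delta A_G$, so $\norm L<1$. Moreover, $b^\top Lb=\theta_\alpha$ and $b^\top b=\sum_{u\in U}c_u\le4d$. Using $(1-x)^{-1}\ge1+x+x^2/2$ on $(-1,1)$, and then Cauchy--Schwarz, we get
\[
 \sum_{u\in U}\bar F_u=b^\top(I-\alpha L)^{-1}b
 \ge b^\top b+\alpha\theta_\alpha+\tfrac12b^\top L^2b
 \ge\sum_{u\in U}c_u+\alpha\theta_\alpha+\frac{\theta_\alpha^2}{8d}.
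\]
The last expression is deterministic and $O(d)$, so multiplying it by $\Prob(\cE)$ changes it by $O(d\delta)$. Finally, \eqref{eq:Lp} with $\tau=\delta$ and Cauchy--Schwarz give $\E R_{uu}^+R_{uu}^\alpha\le c_u+O(\delta)$. Together with \eqref{eq:traceF}, these estimates prove the lemma.
\end{proof}

\section{Two-sided bounds for graph signings}\label{sec:bounds}

\subsection{Graphs of large degree}\label{sec:large}

Keep the parameters \eqref{eq:parameters}. Assume that all pairs of total size at most $n$ are admissible, and let $|S|+|T|=n+1$ and $v\in S$. We use the notation \eqref{eq:BC}. In this subsection, $\E$, $\Prob$, and $\norm\cdot_k$ refer to $\mu_{S-v,T-v}$. The results of Section~\ref{sec:resolvent} are applied to the pair $(S-v,T-v)$ with $U=N$; this defines $m^\pm$ and $\theta_\pm$.

The typical values of $X$ and $Y$ are
\[
 h_+=1-t\sum_{u\in N}m_u^{S-v}(\eta),\qquad
 h_-=1-t\sum_{u\in N}m_u^{T-v}(\eta),
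\]
except that we set $h_-=1$ if $v\notin T$. By \eqref{eq:contract}, both lie in $[1/2,1]$. Put
\[
 \omega=|1-\tr C-h_+|+|1-\tr B-h_-|+\norm B_F+\norm C_F.
\]
For $Q=Q_{S-v}^+(\eta)$, the matrix $C-tQ[N]$ is positive semidefinite, so
\[
 \norm C_F\le t\sqrt d\,\eta^{-2}+\tr(C-tQ[N]).
\]
The same argument applies to $B$. Thus \eqref{eq:diag2} gives $\E\omega=O(\eta)$. Define
\[
 \cE=\{\omega\le p^{-5}\},\qquad\kappa=p^{-3},\qquad f=(Y_+/h_-)^p.
\]
The event $\cE$ does not depend on $s$, and $\Prob(\cE^c)\le\delta$ by Markov's inequality. Since $\E Y=h_-+O(\eta)$, Jensen's inequality gives $\E f\ge1/2$.

\begin{lemma}[Loss from the tilt]\label{lem:loss}
We have
\[
 \E[fq]\le4pt^2\theta_-+O\Bigl(\frac1{pd}\Bigr).
\]
In particular, $\E[fq]\le O(p/d)$.
\end{lemma}

\begin{proof}
If $v\notin T$, then $f=1$ and $\E q=0$. Assume $v\in T$, and let $Q=Q_{T-v}^-(\eta)$. Then $Y\le1-t\,s^\top Q[N]s$, so \eqref{eq:diag1} and \eqref{eq:bonami} give
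\[
 \norm{(Y-h_-)_+}_p=O(\eta+p\eta^{-2}d^{-1/2})=O(\eta).
\]
By Markov's inequality, $\Prob(Y>(1+\kappa)h_-)\le p^{-6p}$.

We modify $f$ on this rare event. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\phi$ vanish on $(-\infty,0]$ and satisfy
\[
 \phi''(y)=p(p-1)h_-^{-p}\,y_+^{p-2}\,\chi\Bigl(\frac{y/h_--1}\kappa\Bigr).
\]
Then $0\le\phi(Y)\le f\le2^p$, and $\phi(Y)=f$ when $Y\le(1+\kappa)h_-$. Since $\norm q_2=O(1)$ by \eqref{eq:Lp}, replacing $f$ by $\phi(Y)$ changes $\E[fq]$ by $O(2^pp^{-3p})=O(1/(pd))$.

We apply Lemma~\ref{lem:comparison} conditionally on $B$ and $C$. The function $\phi$ is convex, $\phi'\le(p/h_-)(1+2\kappa)^{p-1}$, and its derivatives of orders two to four are $O(p^2\kappa^{-2})=O(p^8)$. With $b=(B\xi)_u$,
\begin{gather*}
 \partial_u^2\Phi=4\phi''b^2-2\phi'B_{uu},\qquad
 \partial_u^3\Phi=-8\phi'''b^3+12\phi''bB_{uu},\\
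 \partial_u^4\Phi=16\phi^{(4)}b^4-48\phi'''b^2B_{uu}+12\phi''B_{uu}^2.
\end{gather*}
These vanish unless $\xi^\top B\xi\le1$, and in that case $b^2\le B_{uu}$. So we may take $L_2=(2p/h_-)(1+O(\delta))$ and $L_3,L_4=O(p^8)$.

On $\cE$, Chebyshev's inequality shows that $1-\gamma^\top B\gamma\ge(1-\kappa)h_-$ outside a set of Gaussian measure $O(\omega^2/\kappa^2)=O(\delta^2)$. For a unit vector $e$, this set contributes $O(\delta)$ to $\E_\gamma(e^\top\gamma)^2=1$, by Cauchy--Schwarz. Therefore
\[
 \nu\ge(1-O(\delta))\,\phi'((1-\kappa)h_-)\,\one_\cE\ge(1-O(\delta))\frac p{h_-}\one_\cE.
\]

For the last term of Lemma~\ref{lem:comparison}, put $\beta=\max_uB_{uu}/t$. That term is at most $O(p^8/d)\norm C_F(1+\beta^2)$. By \eqref{eq:Lp}, $\norm\beta_p\le3d^{1/p}\le4$, so $\Prob(\beta>8)\le2^{-p}$. On $\{\beta\le8\}$ we use $\E\norm C_F=O(\eta)$. On $\{\beta>8\}$ we use $\norm C_F\le\tr C$ and H\"older's inequality. The expectation of the term is thus $O(p^8(\eta+2^{-p/4})/d)=O(1/(pd))$.

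Altogether,
\[
 \E[fq]\le\frac{2p}{h_-}\Bigl((1+O(\delta))\,\E\sum_uB_{uu}C_{uu}-(1-O(\delta))\,\E[\one_\cE\tr(BC)]\Bigr)+O\Bigl(\frac1{pd}\Bigr).
\]
Here $\E\sum_uB_{uu}C_{uu}=O(t^2d)$. By Lemma~\ref{lem:twopoint} with $\alpha=-$, the expression in the large parentheses is at most $t^2(\theta_-+O(d\delta))$. Since $h_-\ge1/2$ and $pt^2d\delta=O(1/(pd))$, the lemma follows.
\end{proof}

Now put $h=1/g=(1-\eps)/2$ and
\[
 \psi=(X-h)\bigl((X_+/h)^{p-1}-1\bigr)\ge0.
\]

\begin{lemma}[Gain from the variance]\label{lem:gain}
If $h_+\le h+8\eta$, then $\E[f\psi]-\E[fq]\ge-O(1/(pd))$.
\end{lemma}

\begin{proof}
Since $h\le1/2\le h_+$, we have $|h_+-h|\le8\eta$. Condition on an outcome in $\cE$ of the signs not at $v$. By Chebyshev's inequality, the event
\[
 |X-h|\le\kappa h,\qquad|Y-h_-|\le\kappa h_-
\]
fails with conditional probability $O(\delta^2)$. On this event the mean value theorem gives
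\[
 f\psi\ge(1-\kappa)^{2p}\,\frac{p-1}h\,(X-h)^2\ge(2p-3)(X-h)^2.
\]
By Cauchy--Schwarz and \eqref{eq:bonami} with $k=4$, the complementary event carries an $O(\delta)$ fraction of the conditional mean of $(X-h)^2$. By \eqref{eq:cov}, that mean is at least $2\tr C^2-2\sum_uC_{uu}^2$. So Lemma~\ref{lem:twopoint} with $\alpha=+$ yields
\begin{equation}\label{eq:gain}
 \E[f\psi]\ge(4p-8)\,\E\Bigl[\one_\cE\Bigl(\tr C^2-\sum_uC_{uu}^2\Bigr)\Bigr]
 \ge(4p-8)t^2\Bigl(\theta_++\frac{\theta_+^2}{8d}\Bigr)-O\Bigl(\frac1{pd}\Bigr).
\end{equation}

Next we compare $\theta_-$ with $\theta_+$. The hypothesis gives $t\sum_{u\in N}m_u^{S-v}(\eta)\ge1/2-8\eta$. By \eqref{eq:diag2} and \eqref{eq:Lp},
\[
 m_u^{S-v}(\eta)\le\E(R_{S-v}^+)_{uu}+O(\eta)\le m_u^++O(\delta).
\]
It follows that $\sum_{u\in N}(2-m_u^+)=O(d\delta)$. Since $0\le m^\pm\le2$,
\[
 \theta_--\theta_+\le t\sum_{u\in N}\sum_{w\in N\cap N(u)}\bigl(16-(m_u^+m_w^+)^2\bigr)
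 \le32\,td\sum_{u\in N}(2-m_u^+)=O(d\delta).
\]
Combining this with \eqref{eq:gain} and Lemma~\ref{lem:loss}, the terms $4pt^2\theta_+$ cancel:
\[
 \E[f\psi]-\E[fq]\ge t^2\Bigl(\frac{p\,\theta_+^2}{4d}-8\theta_+\Bigr)-O\Bigl(\frac1{pd}\Bigr).
\]
The quadratic in $\theta_+$ is at least $-64d/p$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pair $(\emptyset,\emptyset)$ is admissible. For the induction step, we show in the setting above that $Z(S,T)>0$ and that (a) and (b) hold at $v$. Positivity for $S=\emptyset$ then follows by symmetry.

\emph{Positivity and condition (a).} By \eqref{eq:meanX} and Lemma~\ref{lem:loss},
\begin{equation}\label{eq:step}
 \E_{S-v,T}X\ge1-t\sum_{u\in N\cap S}\E_{S-v,T}(R_{S-v}^+)_{uu}-O(p/d).
\end{equation}
Every $u\in N\cap S$ has at most $d-1$ neighbors in $S-v$. By (b) for $(S-v,T)$, the right side of \eqref{eq:step} is at least $1/2-O(p/d)$. So \eqref{eq:insertion} gives $Z(S,T)>0$ and
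\[
 \lambda:=\bigl(Z(S-v,T)/Z(S,T)\bigr)^{1/p}\le2+\eta^2.
\]
Now bound the sum in \eqref{eq:step} by \eqref{eq:Lp} instead, and use $m^{S-v}\le m^S$ and \eqref{eq:dyson}. With $m=m_v^S(\tau)$, this gives $1/\lambda\ge1/m-2\tau^2-24td\tau$. By \eqref{eq:contract},
\[
 \lambda-m=\lambda m\Bigl(\frac1m-\frac1\lambda\Bigr)\le8\tau^2+24\tau(1-\tau/3)=24\tau.
\]

\emph{Condition (b).} Suppose $|N\cap S|\le d-1$. Since $\E_{S,T}(R_S^+)_{vv}=\E[fX_+^{p-1}]/\E[fX_+^p]$, we must show that
\[
 J:=\E\bigl[f\,(X-h)(X_+/h)^{p-1}\bigr]\ge0.
\]
By the definitions of $q$ and $\psi$,
\[
 J=\bigl(1-h-\E_{S-v,T}\tr C\bigr)\,\E f+\E[f\psi]-\E[fq].
\]
The factor in parentheses is at least $\eps$, by (b) for $(S-v,T)$ and \eqref{eq:relations}. It is also at least $h_+-h-7\eta$, by \eqref{eq:Lp} and $24td\le7$. If $h_+>h+8\eta$, then Lemma~\ref{lem:loss} gives $J\ge\eta/2-O(p/d)>0$. Otherwise Lemma~\ref{lem:gain} gives
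\[
 J\ge\frac K{2pd}-O\Bigl(\frac1{pd}\Bigr).
\]
The implied constant does not depend on $K$, so a large absolute $K$ makes $J\ge0$.

Hence all pairs are admissible, and $Z(V,V)>0$. Some signing therefore satisfies
\[
 \rho(A_\sigma)^2<r^2=\frac{4(d-1)}{(1-\eps)^2}=4(d-1)+O(K/p).
\]
This proves the theorem for $d$ above an absolute threshold. The remaining degrees are covered by $\rho(A_\sigma)\le d$ after enlarging $K_0$.
\end{proof}

\subsection{Graphs of arbitrary degree}\label{sec:alldegrees}

For \eqref{eq:uniform} we use one vertex set and a maximizing signing, following~\cite{Bei26a,Bei26b}. Inequality \eqref{eq:beiruty} below is from~\cite{Bei26b}. The improvement comes from averaging the whole product $XY$ over the new signs.

\begin{proof}[Proof of \eqref{eq:uniform}]
For $d\le3$, use $\rho(A_\sigma)\le d$. Let $d\ge4$ and $r^2=14d/3-4$, so that $t\le3/44$ and $td\le3/11$. Put
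\[
 c=(d-1)t=\frac{3-2t}{14}\in\Bigl[\frac9{44},\frac3{14}\Bigr],\qquad
 \ell=\frac3{8c}\ge\frac74,\qquad Z_*(S)=\max_\sigma D_S^+D_S^-.
\]
We prove by induction on $|S|$ that $Z_*(S)>0$, and that
\begin{equation}\label{eq:maxinduction}
 Z_*(S)\ge(1-\ell kt)^2Z_*(S-v)
\end{equation}
whenever $v\in S$ has $k\le d-1$ neighbors in $S$.

Fix $v\in S$ and a signing attaining $Z_*(S-v)$, and resample the signs at $v$ uniformly. We use \eqref{eq:BC} with $T=S$ and with $N$ replaced by $N(v)\cap S$. The case $k=|N|=0$ is trivial. Regard $R^\pm=R_{S-v}^\pm$ as matrices on $S-v$, and for $u\in N$ put
\[
 x_u=\tfrac12(R_{uu}^++R_{uu}^-),\qquad y_u=(R_{uu}^+R_{uu}^-)^{1/2}\ge1.
\]

\emph{Diagonal entries.} Let $u\in N$ have $j\le d-1$ neighbors in $S-v$. Maximality and induction give $y_u^2\le Z_*(S-v-u)/Z_*(S-v)\le(1-\ell jt)^{-2}$. Thus $y_u\le8/5$ and $jt\ge\vartheta(y_u)$, where $\vartheta(y)=(1-1/y)/\ell$.

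Write $R_{uu}^\pm=1/(1-q_\pm)$. Here $q_\pm=a^\top(I\mp W')^{-1}a$ with $W'=W[S-v-u]$ and $a^\top a=jt$. Cauchy--Schwarz gives $(jt)^2\le q_\pm(jt\mp a^\top W'a)$, and hence
\begin{equation}\label{eq:beiruty}
 2q_+q_-\ge jt\,(q_++q_-).
\end{equation}
After multiplication by $y_u^2$, this reads $x_u\le y_u^2-(y_u^2-1)/(2-jt)$. Consequently,
\[
 x_u\le\Sigma(y_u),\qquad\text{where}\quad\Sigma(y)=y^2-\frac{y^2-1}{2-\vartheta(y)}.
\]
On $[1,8/5]$ we have $0\le\vartheta\le c$, and so
\[
 \Sigma'(y)=2y\,\frac{1-\vartheta}{2-\vartheta}-\frac{1-y^{-2}}{\ell(2-\vartheta)^2}\ge0.88-0.18=0.7.
\]
Thus $x_u\le\bar x:=\Sigma(8/5)=1+\frac{39}{25}\cdot\frac{1-c}{2-c}<1.7$. It follows that $\E(2-X-Y)\le2td\,\bar x<1$. Since $X,Y\le1$, some choice of signs has $X,Y>0$. This proves $Z_*(S)>0$.

\emph{The mean of $XY$.} Now let $k\le d-1$, and put $b=kt\le c$ and $P=(1-\ell b)^2\ge25/64$. The positive definite matrices $2R^+-I$ and $2R^--I$ are inverse to each other. For $M\succ0$ we have $M^{-1}[N]\succeq M[N]^{-1}$, so $\tr(M[N]M^{-1}[N])\ge k$. This gives $\tr(R^+[N]R^-[N])\ge\sum_ux_u$. By \eqref{eq:cov} and Cauchy--Schwarz,
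\[
 \E XY\ge1-2t(1-t)\sum_u\Sigma(y_u)+t^2\Bigl(\sum_uy_u\Bigr)^2-2t^2\sum_uy_u^2.
\]
The right side decreases in each $y_u\in[1,8/5]$, because $0.7(1-t)>8c/5$. Therefore
\[
 \E XY-P\ge\Gamma(b):=1-2b\Bigl((1-t)\bar x+\frac{64}{25}t\Bigr)+\frac{64}{25}b^2-(1-\ell b)^2.
\]
The function $\Gamma$ is concave and $\Gamma(0)=0$, so $\Gamma(b)\ge(b/c)\Gamma(c)$. Substituting $c=(3-2t)/14$ gives
\begin{align*}
 \Gamma(c)&=\frac{39}{64}-\frac{16}{1225}(75-44t-4t^2)+\frac{78}{25}\Bigl(0.12-0.2096\,t+\frac{2.4192\,t^2}{25+2t}\Bigr)\\
 &\ge0.0041-0.08\,t+0.35\,t^2.
\end{align*}
The last expression is decreasing and positive on $[0,3/44]$, and it exceeds $0.0025$ at $t=3/142$. Since $k\ge10$ forces $t\le3/142$, we obtain
\begin{equation}\label{eq:margin}
 \E XY-P>0,\qquad\text{and}\qquad\E XY-P>0.0025\,b/c\quad\text{if }k\ge10.
\end{equation}

\emph{Excluding two negative factors.} Write $(X+Y)/2=1-b-z$. Since $R^++R^-\succeq2I$, the variable $z$ is a positive semidefinite quadratic form in $s$, with
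\[
 \E z\le b(\bar x-1)\le0.148\,b/c.
\]
Such a form satisfies $z\le k\,\E z$. It also satisfies $\E z^6\le10395(\E z)^6$, by Minkowski's inequality and Khintchine's bound $\E(e^\top s)^{12}\le11!!=10395$ for unit vectors $e$.

Suppose that \eqref{eq:maxinduction} fails. Then $XY>P$ is possible only when $X,Y<0$. In that case $5/8<\sqrt{XY}\le z-11/14$, so $z>1.4$ and
\[
 XY-P\le\Bigl(z-\frac{11}{14}\Bigr)^2-\frac{25}{64}\le z(z-1.4)\le0.022\,z^6.
\]
If $k\le9$, then $z<1.4$ always, so $\E XY\le P$. If $k\ge10$, then
\[
 \E XY-P\le0.022\cdot10395\cdot0.148^6\,b/c<0.0025\,b/c.
\]
Both conclusions contradict \eqref{eq:margin}. This completes the induction, and $Z_*(V)>0$ gives \eqref{eq:uniform}.
\end{proof}

\section{The triangle obstruction}\label{sec:lower}

Beiruty's counterexample~\cite{Bei26a} is a tree with one layer of triangles. We insert a layer every $\Theta(d)$ levels, and use the local test values of~\cite{Bei26a} at each triangle.

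\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=d-1\ge3$ and $L=18k+2$, and let $n$ be large. Build a rooted tree of depth $nL$ as follows. A vertex at depth $jL+1$, $0\le j<n$, is an \emph{apex}, and two of its children are \emph{marked}. Marked vertices have $k-1$ children, and all other non-leaves have $k$ children. Join the two marked children $x',x''$ of each apex $x$.

The resulting graph has maximum degree $d$. By K\"onig's completion theorem (see~\cite{EK67}), it is an induced subgraph of a finite $d$-regular graph, so it suffices to treat this graph. Write $|x|$ for depth, and put $\pi_j=(1-2/k^2)^j$. For $jL\le i\le(j+1)L$, there are at most $\pi_jk^i$ vertices at depth $i$, with equality for $i\le jL+2$.

Fix a signing. Conjugating by a diagonal sign matrix, we may assume that all tree edges are positive. Then $A_\sigma=A_0+A_1$, where $A_0$ is the adjacency matrix of the tree and $A_1$ carries the signs $\sigma_x$ of the edges $x'x''$. Conjugation by $\diag((-1)^{|x|})$ turns $-A_\sigma$ into $A_0-A_1$. Hence $A_0\pm A_1\preceq\rho(A_\sigma)I$.

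Let $w$ vanish at the root and at the leaves, and put $\hat w_x=k^{-|x|/2}w_x$. Writing $y^-$ for the parent of $y$, we have
\begin{align*}
 \mathcal Q_\pm(w):={}&k^{-1/2}\,\hat w^\top\bigl(2\sqrt k\,I-A_0\mp A_1\bigr)\hat w\\
 ={}&\sum_{y\ne\text{root}}k^{-|y|}(w_y-w_{y^-})^2
 +\sum_{x\text{ apex}}k^{-|x|-2}\bigl(w_{x'}^2+w_{x''}^2\mp2\sigma_x\sqrt k\,w_{x'}w_{x''}\bigr).
\end{align*}

We take $w^\pm=F\pm H$, defined as follows. Set $F_0=F_n=0$ and $F_j=\pi_j^{-1/2}$ for $0<j<n$. The function $F$ equals $F_j$ at depths $jL$, $jL+1$, and $jL+2$. The function $H$ vanishes at the depths $jL$. It equals $\sigma_xF_jk^{-3/2}$ at an apex $x$ of depth $jL+1$ and at its unmarked children, and it equals $\sigma_xF_jk^{-1/2}$ at $x'$ and $x''$. Both functions are linear along each descending path from depth $jL+2$ to depth $(j+1)L$.

Consider the contribution of the depths $jL+1,\ldots,(j+1)L$ to $\frac12(\mathcal Q_+(w^+)+\mathcal Q_-(w^-))$, for $1\le j\le n-2$. The edges entering the apexes, the edges leaving them, and the apex terms contribute
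\[
 \frac1{k^3}+\frac2k\bigl(k^{-1/2}-k^{-3/2}\bigr)^2+\frac1{k^2}\Bigl(2+\frac2k-4\Bigr)
 =-\frac1{k^3}+\frac2{k^4}\le-\frac1{3k^3}.
\]
Since $\pi_j(F_{j+1}-F_j)^2\le4/k^4$, the remaining $18k$ levels contribute at most
\[
 \frac1{18k}\Bigl(\frac1{k^3}+\frac2{k^2}+\frac4{k^4}\Bigr)\le\frac1{6k^3}.
\]
The blocks $j=0$ and $j=n-1$ contribute at most $1$ each. Each level contributes at most $9/7+1/3<2$ to the average of the squared lengths of $\hat w^+$ and $\hat w^-$, so this average is at most $2nL\le38kn$. Therefore
\[
 \rho(A_\sigma)-2\sqrt k\ge\sqrt k\cdot\frac{(n-2)/(6k^3)-2}{38kn}.
\]
The right side does not depend on $\sigma$ and tends to $k^{-7/2}/228$ as $n\to\infty$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Conjecture~\ref{conj} fails only by an amount that vanishes as the degree grows. For $d\ge4$, we have shown that
\[
 \frac1{250}(d-1)^{-7/2}\le\rho_d-2\sqrt{d-1}\le O(d^{-33/64}).
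\]
We have not determined the true exponent. Sharper resolvent estimates should allow a larger power $p$, and hence a smaller error, but we do not expect this alone to close the gap.

The best universal coefficient $\sup_d\rho_d/\sqrt{d-1}$ also remains unknown. It lies in $(2,\,2\sqrt{11}/3]$. Since $\rho_d/\sqrt{d-1}\to2$, the supremum is attained at some finite degree.

Finally, our proofs do not give an efficient algorithm. It would be interesting to know whether a signing with $\rho(A_\sigma)\le(2+o(1))\sqrt d$ can be found in polynomial time on every graph.

\section*{Statement on AI Usage}

This manuscript, including its proofs, was produced by an AI model. It has not been independently refereed or checked by computer.

\begin{thebibliography}{99}

\bibitem{AEK17} O.~Ajanki, L.~Erd\H os, and T.~Kr\"uger. Universality for general Wigner-type matrices. \emph{Probab. Theory Related Fields}, 169:667--727, 2017.

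\bibitem{BvH16} A.~S. Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.}, 44:2479--2506, 2016.

\bibitem{Bei26a} J.~Beiruty. Counterexamples to the Bilu--Linial signing conjecture in every degree $d\ge3$ and an improved upper bound. arXiv:2611.37383, 2026.

\bibitem{Bei26b} J.~Beiruty. An improved bound for Bilu--Linial graph signings in deterministic polynomial time. arXiv:2612.00571, 2026.

\bibitem{BL06} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 26:495--519, 2006.

\bibitem{Eat70} M.~L. Eaton. A note on symmetric Bernoulli random variables. \emph{Ann. Math. Statist.}, 41:1223--1226, 1970.

\bibitem{EK67} P.~Erd\H os and P.~Kelly. The minimal regular graph containing a given graph. In \emph{A Seminar on Graph Theory}, pages 65--69. Holt, Rinehart and Winston, 1967.

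\bibitem{Har04} G.~Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields}, 130:415--440, 2004.

\bibitem{HL72} O.~J. Heilmann and E.~H. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 25:190--232, 1972.

\bibitem{JSS26} A.~Jadbabaie, A.~Saberi, and S.~Sra. Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855, 2026.

\bibitem{LZ26} F.~Lin and H.~Zhou. Improved bounds for the Bilu--Linial conjecture via spectral recovery from mixed determinantal polynomials. arXiv:2609.15715, 2026.

\bibitem{LPS88} A.~Lubotzky, R.~Phillips, and P.~Sarnak. Ramanujan graphs. \emph{Combinatorica}, 8:261--277, 1988.

\bibitem{MSS15} A.~W. Marcus, D.~A. Spielman, and N.~Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.}, 182:307--325, 2015.

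\bibitem{MOP20} S.~Mohanty, R.~O'Donnell, and P.~Paredes. Explicit near-Ramanujan graphs of every degree. In \emph{Proc. 52nd STOC}, 2020.

\bibitem{Nil91} A.~Nilli. On the second eigenvalue of a graph. \emph{Discrete Math.}, 91:207--210, 1991.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{RS21} M.~Ravichandran and N.~Srivastava. Asymptotically optimal multi-paving. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{Xu26} Z.~Xu. A 3-regular counterexample to the Bilu--Linial signing conjecture. arXiv:2609.15591, 2026.

\end{thebibliography}

\end{document}
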